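# Approximating the crossing number in all graphs, with a near-linear bound in the odd crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time $2^{O(\sqrt{\log n\log\log n})}$-approximation for the crossing number of an arbitrary graph, with no dependence on the maximum degree. For bounded-degree graphs, and for graphs with a prescribed rotation system, we obtain a polylogarithmic approximation. We also prove that a graph with odd crossing number $k$ has crossing number at most $k\log^{O(1)}(k+2)$.

## 1. Introduction

Let $\operatorname{cr}(G)$ be the crossing number of a simple graph $G$ with $n$ vertices and maximum degree $\Delta$.

**Previous results.** Chuzhoy, Mahabadi and Tan [CMT] gave an $O(n^{1/2-\varepsilon}\operatorname{poly}\Delta)$-approximation. They reduced the problem to *crossing number with rotation system* (MCNwRS), where the input is a multigraph and the cyclic order of the edges at each vertex is prescribed up to reversal. To my knowledge, the best ratio known is
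$$2^{O((\log n)^{7/8}\log\log n)}\operatorname{poly}(\Delta),$$
due to Chuzhoy and Tan [CT]. Both papers note that no nontrivial approximation is known for unbounded degree.

The *pair crossing number* $\operatorname{pcr}(G)$ minimizes the number of pairs of edges that cross. The *odd crossing number* $\operatorname{ocr}(G)$ minimizes the number of pairs that cross an odd number of times. Thus $\operatorname{ocr}\le\operatorname{pcr}\le\operatorname{cr}$. The best general converse bounds I know are $\operatorname{cr}\le 2\operatorname{ocr}^2$, by Pach and Tóth [PT], and $\operatorname{cr}=O(\operatorname{pcr}^{3/2})$, by Solé Pi [SP].

**New results.** All algorithms are randomized and run in polynomial time. The guarantees hold in expectation, and with high probability after repetition.

**Theorem 1.** The crossing number of an arbitrary $n$-vertex graph can be approximated within a factor $2^{O(\sqrt{\log n\log\log n})}$.

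**Theorem 2.** MCNwRS on $m$ edges can be approximated within a factor $O(\log^{45}m)$. Consequently, the crossing number can be approximated within $O(\log^{45}n)$ when $\Delta\le3$, and within $(\Delta\log n)^{O(1)}$ in general.

**Theorem 3.** If $\operatorname{ocr}(G)=k$, then $\operatorname{cr}(G)=O(k\log^{44}(k+2))$. The same bound therefore holds with $k=\operatorname{pcr}(G)$.

The algorithms output drawings. The exponents are not optimized. A polylogarithmic ratio independent of $\Delta$ remains open.

**Method.** A rotation system and a spanning tree determine a drawing in which two non-tree edges cross exactly when their fundamental cycles have odd intersection number. This lets us compare with an optimal drawing by linear algebra. Section 3 constructs a random spanning tree that is good for every rotation system. Section 4 chooses the rotations by rounding a Min-UnCut relaxation with QuickSort. Section 5 handles prescribed rotations with only a polylogarithmic loss.

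**Credit.** Parity arguments for drawings go back to van Kampen [vK] and Tutte [T]. Routing to a random root with small squared congestion appears in [C, CMT, CT]. The dichotomy in Lemma 6, the gluing of subinstances through inner and outer routers, and the use of Gomory–Hu trees for this purpose follow [CT]. Lower bounds from embedded cliques are used in [KM]. The contraction rounds are modelled on [AKPW]. Min-UnCut is connected to tree layouts in [B+], and QuickSort on tournaments is from [ACN]. Section 6 adapts [PSS].

Besides linear programming and maximum flow, we use the following results.

- **Van Kampen [vK].** In a general-position drawing of $K_5$, the total number of crossings between disjoint edges is odd.
- **Leighton–Rao [LR].** Given a multiset of $j$ terminals in an $n$-vertex graph, one can efficiently do one of two things. Either route $1/j$ between every ordered pair of terminals with congestion $\rho$, or find a cut with $j_A,j_B\ge1$ terminals on its sides and $O(\log n/\rho)\min(j_A,j_B)$ edges.
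- **Min-UnCut [ACMM].** For equations $x=\pm y$ in $N$ variables with values $\pm1$, the minimum number of violated equations can be approximated within $O(\sqrt{\log N})$.
- **Gomory–Hu [GH].** Given vertices $z_1,\dots,z_r$, one can efficiently find a vertex partition $W_1,\dots,W_r$ with $z_i\in W_i$, and a tree on $\{1,\dots,r\}$, such that each tree edge $ij$ induces a minimum $z_i$–$z_j$ cut.
- **[CMT, Theorem 1.3].** Crossing number reduces to an MCNwRS instance whose size and optimum are at most $\operatorname{cr}(G)(\Delta\log n)^{O(1)}$. A solution of value $x$ yields a drawing of $G$ with at most $(x+\operatorname{cr}(G))(\Delta\log n)^{O(1)}$ crossings. This is used only for the last clause of Theorem 2.

## 2. Preliminaries

From now on, graphs may have loops and parallel edges. We may assume that the input is connected. It has $m$ edges, and $\lambda=\log_2(m+2)$. All auxiliary objects have size polynomial in $m$. We write $e(A,B)$ for the number of edges between $A$ and $B$.

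### 2.1 Certificates

Fix a direction on every edge and regard walks as integer chains. A *cycle* is an integer chain with zero boundary.

A *ribbon graph* is a graph with a rotation system, meaning a clockwise cyclic order of the half-edges at each vertex. Thickening its vertices to discs and its edges to bands gives an oriented surface. Let $\omega(c,c')\in\mathbb Z_2$ be the intersection number of two cycles on this surface.

Deleting edges restricts $\omega$. Contracting a non-loop edge, with the two rotations spliced together, preserves the surface and $\omega$. A contraction can be undone in a drawing without adding crossings.

For a spanning tree $T$, let $C_f$ be $f$ minus the tree path with the same boundary. Thus $C_f=0$ for $f\in T$.

**Fact A.** There is a drawing with the given rotations whose number of crossings is the number of pairs $\{f,g\}$ with $\omega(C_f,C_g)=1$.

Indeed, contract $T$ and draw the resulting loops as chords of the disc complementary to the vertex. Two chords cross exactly when their ends alternate.

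A *certificate* is an antisymmetric integer matrix $X$, indexed by the edges and viewed as a bilinear form, such that
$$X(c,c')\equiv\omega(c,c')\pmod 2\qquad\text{for all cycles }c,c'.$$
Its size $|X|$ is the number of unordered pairs with a nonzero entry. Certificates restrict to subgraphs.

**Fact B.** A drawing with $k$ oddly crossing pairs gives a certificate of size $k$ for its rotation system.

To see this, put entries $\pm1$ on the odd pairs. The drawing extends to an immersion of the surface in the plane. Curves representing $c$ and $c'$ cross an even number of times in the plane. These crossings come from the surface or from overlapping bands, and an overlap of $e$ and $f$ contributes $c(e)c'(f)+c(f)c'(e)$ modulo 2.

The next fact follows from the invariance of $\omega$ under contraction.

**Fact C.** Obtain $G'$ by contracting a forest and deleting some edges. Suppose that $\hat e$ is $e$ plus a chain in the forest, and that $e\mapsto\hat e$ maps cycles of $G'$ to cycles of $G$. If $X$ is a certificate for $G$, then $X'(e,f)=X(\hat e,\hat f)$ is a certificate for $G'$.

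### 2.2 Routing

A multiset of vertices, called *terminals*, is *$\alpha$-routable* if there are a random root and random walks from all terminals to that root that traverse each edge at most $\alpha$ times in total, in expectation. Such a *router* can be found by linear programming. A set of half-edges is treated as the multiset of their vertices. Congestion parameters are always at least 1.

If a cut $(A,B)$ has $k_A$ and $k_B$ terminals on its sides, then
$$\min(k_A,k_B)\le\alpha\, e(A,B).\tag{1}$$

We use two composition rules.

- **(R1)** Suppose new terminals can be sent with congestion $\alpha'$ to an $\alpha$-routable multiset, each member of which receives at most $\theta$ units. Then they are $(\alpha'+\theta\alpha)$-routable.
- **(R2)** Suppose terminals are $\alpha'$-routable after some disjoint sets are contracted. Suppose also that, inside each set, its terminals and outgoing half-edges together are $\alpha$-routable. Then the terminals are $O(\alpha\alpha')$-routable before contraction. Each visit to a contracted vertex is expanded through the root of its router.

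The following is a standard well-linked decomposition with one additional property.

**Lemma 4.** There is an integer $\rho=O(\lambda^2)$ with the following property. Let $F$ have $k$ terminals, at least one in each component, and let $D\ge1$ be an integer. One can efficiently partition $F$ into connected parts so that:

1. At most $k/(20D)$ edges join different parts.
2. In each part, its terminals together with $D$ copies of each outgoing half-edge are $\rho D$-routable.
3. If $D=1$, then for each part $C$, the outer ends of the edges leaving $C$ are joined to distinct terminals by edge-disjoint paths in $F-C$.

*Proof.* Replacing each edge by $D$ parallel copies reduces to $D=1$. Whenever an edge is cut, its two half-edges become new terminals.

Suppose the $j$ terminals of a part are not $\rho$-routable, and take the Leighton–Rao cut. Attach the terminals on its two sides to a source and a sink by unit edges, and replace the cut by a minimum cut in this network. The number of terminals changing sides is at most the old cut size. So the new cut $(A,B)$ satisfies $e(A,B)\le\varphi\min(j_A,j_B)$ with $\varphi=O(\lambda/\rho)$. Split along it.

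A maximum flow joins the cut edges to distinct terminals by edge-disjoint paths within $A$, and likewise within $B$. Concatenating these paths over successive splits proves property 3.

Choose $\rho$ so that $\varphi\le1/(50\log_2k)$. Give a terminal in a part with $j$ terminals the budget $1+\log_2j/(10\log_2k)$. After a split, neither side has more than $j$ terminals, and the smaller side has at most $j/\sqrt2$. Each old terminal on the smaller side releases at least $1/(20\log_2k)$, which pays for the new terminals. So there are at most $1.1k$ terminals at the end, proving property 1.

Every component of every part contains a terminal, so the final parts are connected. ∎

## 3. Random trees

Every tree in this section is sampled in polynomial time, **without reference to the rotations or the certificate**. In a rooted tree, $P_x$ denotes the path from $x$ to the root.

**Lemma 5.** In a connected graph, suppose a flow sends one unit from each terminal to a vertex $u$, with load $f(a)$ on edge $a$. One can sample a spanning tree rooted at $u$ such that $\mathbb E\,\#\{x:a\in P_x\}\le f(a)$ and, for every antisymmetric $X$,
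$$\mathbb E\,\#\{(x,y):X(P_x,P_y)\ne0\}\le2\sum_{(a,b):X(a,b)\ne0}f(a)f(b).$$
Here $x,y$ range over the terminals.

*Proof.* Make the flow acyclic. Each vertex with outgoing flow independently chooses an outgoing edge, with probability proportional to its flow. Extend the resulting tree arbitrarily to a spanning tree. Put $p_x(a)=\Pr[a\in P_x]$. Flow conservation gives $\sum_xp_x(a)\le f(a)$.

The common part $R$ of $P_x$ and $P_y$ has $X(R,R)=0$. So if $X(P_x,P_y)\ne0$, some nonzero entry $(a,b)$ has $a\in P_x\setminus P_y$ and $b\in P_y$, or the same holds with $x$ and $y$ exchanged. Expose $P_y$ first. Until it meets $P_y$, the walk from $x$ uses fresh choices. Hence
$$\Pr[a\in P_x\setminus P_y,\ b\in P_y]\le p_x(a)p_y(b).$$
Summing proves the lemma. ∎

**Lemma 6.** Suppose $k$ terminals are $\alpha$-routable in a connected graph $F$. One can sample a rooted spanning tree such that:

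- (a) $\mathbb E\,\#\{x:a\in P_x\}=O(\alpha\lambda)$ for every edge $a$;
- (b) $\mathbb E\,\#\{(x,y):X(P_x,P_y)\ne0\}=O(\alpha^2\lambda^2)|X|$ for every certificate $X$ of every rotation system on $F$.

*Proof.* By linear programming, find a distribution $\mu$ on paths, with polynomial support, whose endpoints are two independent uniform terminals and which uses each edge with probability at most $2\alpha/k$. Let $p$ be the probability that two independent samples share a vertex.

*Case 1: $p\le1/30$.* We show that every certificate is large.

Choose five independent uniform terminals, numbered $0,\dots,4$. Join each pair by a path $Q_{ij}$ sampled from $\mu$ conditioned on its endpoints. There are fifteen pairs of paths with disjoint index sets, and each consists of two independent samples of $\mu$.

Suppose that in all fifteen pairs the two paths are vertex-disjoint. Let $\Sigma(X)$ be the sum of $X(Q,Q')$ over these pairs. Draw $F$ with the given rotations, and let $X_0$ be the certificate from Fact B. Perturbing the ten paths gives a drawing of $K_5$, so $\Sigma(X_0)$ is odd.

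Put $c_{ij}=Q_{0i}+Q_{ij}-Q_{0j}$. Expanding gives
$$\Sigma(X)\equiv X(c_{12},c_{34})+X(c_{13},c_{24})+X(c_{14},c_{23})\pmod2,$$
because each term $X(Q_{0i},Q_{0j})$ occurs twice. So $\Sigma(X)$ is odd for every certificate $X$. A union bound now gives
$$1\le15p+15\cdot2|X|(2\alpha/k)^2,$$
and hence $k^2=O(\alpha^2|X|)$.

Thus (b) holds for every tree. For (a), choose a uniform terminal as the root, and apply Lemma 5 to the flow obtained by conditioning $\mu$ on that endpoint.

*Case 2: $p>1/30$.* We construct a random root and flow with
$$\mathbb E f(a)^2=O(\alpha^2\lambda^2)\quad\text{for every edge }a.\tag2$$
Lemma 5 and Cauchy–Schwarz then give (a) and (b).

Let $N_0=k|\operatorname{supp}\mu|$, and take $\lceil N_0\mu(Q)\rceil$ copies of each path $Q$. This gives $N\in[N_0,2N_0]$ paths. Each edge lies on $O(\alpha N/k)$ of them, and each terminal starts $O(N/k)$ of them. At least $N^2/120$ ordered pairs intersect, counting a path as meeting itself.

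Repeatedly discard a path that meets fewer than $N/240$ remaining paths. Each removal loses fewer than $N/120$ ordered pairs, so some paths survive. Let $\Omega$ be the set of ordered intersecting pairs $(i,j)$ of survivors. Then $|\Omega|\ge(N/240)^2$. For each pair choose a common vertex $v_{ij}=v_{ji}$.

For fixed $i$, order the pairs $(i,j)$ cyclically by the position of $v_{ij}$ along path $i$. A *step* walks along path $i$ from one of these pairs to the next. Each edge of the path belongs to at most two steps.

Let $2^h$ be the largest power of two not exceeding $\max(1,N/240)$. From a state $s\in\Omega$, perform the following walk.

- In stage $t=1,\dots,h$, take a uniformly random number of steps from $\{1,\dots,2^t\}$. On reaching $(i,j)$, switch to $(j,i)$.
- Finally, walk to the starting terminal of the current path. Then follow a sample of $\mu$ conditioned to start there.

For every $s$, the walk ends at a uniform terminal. Reversing it and multiplying by $k$ gives a flow $f_s$ from the terminals to the vertex of $s$. Choose $s$ uniformly from $\Omega$.

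Fix a path $i$ and an edge $a$ on it. Let $g_{t,i}(s)$ be the expected number of traversals of $a$ made along path $i$ in stage $t$. For any fixed $s$, stage $t$ uses path $i$ with probability at most $2^{1-t}$. Hence $g_{t,i}(s)\le2^{2-t}$.

Steps and switches are permutations of $\Omega$, so they preserve the uniform distribution. Hence $\mathbb E_s\,g_{t,i}(s)\le2^{t+1}/|\Omega|$. Multiplying the two bounds gives
$$\mathbb E_s\,g_{t,i}(s)^2\le8/|\Omega|=O(N^{-2}).$$

In the final stage, each path is current with probability at most $2^{-h}=O(1/N)$. So this stage traverses $a$ an expected $O(\alpha/k)$ times, for every $s$. The triangle inequality in $L^2$, over the $h=O(\lambda)$ stages and the $O(\alpha N/k)$ paths through $a$, proves (2). ∎

For edge weights $w$, let $|X|_w$ be the sum of $w(e)w(f)$ over the unordered pairs with $X(e,f)\ne0$.

**Lemma 7 (contraction).** Let $0\le w'\le w$ be integer edge weights, with $w=D$ on all non-loop edges. Partition the vertices into connected clusters. Suppose that in each cluster the half-edges of non-loop edges $e$, each taken $w'(e)$ times, are $\alpha D$-routable.

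Contract an independent tree from Lemma 6 in each cluster, and delete the remaining edges with $w'=0$. Then Fact C turns any certificate $X$ into a certificate $X'$ with
$$\mathbb E|X'|_{w'}=O(\alpha^2\lambda^2)|X|_w.$$

*Proof.* For an edge $e$ from $x$ to $y$, put $\hat e=-P_x+e+P_y$. For a loop, $\hat e=e$. Expand $X(\hat e,\hat f)$ and count its nonzero terms, with weights.

Edge–edge terms contribute at most $|X|_w$. Edge–path terms contribute $O(\alpha\lambda)|X|_w$ by Lemma 6(a). Terms with paths in different clusters contribute $O(\alpha^2\lambda^2)|X|_w$ by (a) and independence. Terms with paths in the same cluster satisfy the same bound by (b). The factors of $D$ in these estimates are absorbed by the weights of the tree edges. ∎

**Proposition 8.** There is $\beta=2^{O(\sqrt{\lambda\log\lambda})}$ such that, in any connected graph $G$, one can sample a spanning tree with the following properties.

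- (a) For every rotation system and certificate $X$, we have $\mathbb E\,\#\{\{f,g\}:X(C_f,C_g)\ne0\}\le\beta|X|$.
- (b) For every antisymmetric integer matrix $Y$, we have $\mathbb E\,\#\{\{f,g\}:Y(C_f,C_g)\ne0\}\le\beta(|Y|+2\operatorname{cr}(G))$.

*Proof.* Put $D=2^{\lceil\sqrt{\lambda\log\lambda}\rceil}$. Give non-loop edges weight $D$ and loops weight 1. Apply Lemma 4 with the half-edges of non-loop edges as terminals. Then apply Lemma 7, with new weight $D$ between parts and 1 inside parts.

This round multiplies the expected weighted certificate size by $O(\lambda^6)$, and divides the number of non-loop edges by at least $D$. After at most $1+\log_Dm$ rounds, one vertex remains.

The contracted edges form a spanning tree, and the composite of the maps $e\mapsto\hat e$ sends $f$ to $C_f$. The initial weighted size is at most $D^2|X|$. This proves (a) with $\beta=D^2\,O(\lambda^6)^{1+\log_Dm}$.

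For (b), let $X$ be the certificate of an optimal drawing. Apply (a) to the two certificates $X$ and $X+2Y$. ∎

## 4. Choosing the rotations: proof of Theorem 1

### 4.1 QuickSort on tournaments

A tournament is an antisymmetric function $t(y,z)=\pm1$ on distinct elements. Write $y\to z$ if $t(y,z)=1$.

Each element owns some number of *tokens*, and all tokens are ordered uniformly at random. Rank the elements by their first tokens, with tokenless elements last in a fixed order. QuickSort takes the top-ranked element $u$ as its pivot and outputs
$$\mathrm{QS}(\{y:y\to u\}),\quad u,\quad\mathrm{QS}(\{y:u\to y\}).$$
Reversing the tournament reverses the output.

A *module* is a set whose members compare identically with every outside element. A *splitter* of $z,w$ is a third element that compares differently with them.

**Lemma 9.**

- (a) A module is an interval of the output, ordered as by QuickSort on the module alone. The rest of the order is unchanged if the module is replaced by one element with its best rank.
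- (b) Suppose each element owns one token. If two tournaments differ on $d$ pairs, then their outputs under the same token order differ on an expected $O(d\lambda^2)$ pairs.
- (c) Suppose the splitters of $z,w$ own $d$ tokens. The elements strictly between $z$ and $w$ in the output own an expected $O(d\lambda)$ tokens. If $z$ owns $h\ge1$ tokens, the output disagrees with $t(z,w)$ with probability at most $d/h$.

*Proof.* The *weight* of a set, or of a recursive call, is its number of tokens. Given the preceding calls, the first token in a call is uniform.

Consider a call of weight $W>0$. Let $B$ be the total weight of the elements that, together with their out-neighbours, have weight below $W/8$. Counting pairs of their tokens gives $B^2/2\le BW/8$, so $B\le W/4$. The same holds for in-neighbours. Thus, with probability at least $1/2$, both subcalls have weight at most $7W/8$. It follows that **a fixed element lies in an expected $O(\lambda)$ calls of positive weight.**

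(a) Pivots outside a module $A$ do not split it. The first pivot in $A$ divides the other elements exactly as a single representative would. The claim then follows from a fact that is immediate by induction: if every arc between $U$ and $U'$ points to $U'$, the output on $U\cup U'$ is $\mathrm{QS}(U),\mathrm{QS}(U')$.

(b) By the triangle inequality, assume that only the pair $\{y,z\}$ differs. The runs agree until one of these elements, say $y$, is the pivot of a call containing both. In a call of size $W$, this has probability $2/W$. Then $z$ changes sides, which affects at most $W$ pairs containing $z$.

For either side $U$, the runs on $U$ and $U\cup\{z\}$ agree until $z$ is the pivot. In a call of size $W'\le W$, this has probability $1/W'$ and affects at most $W'^2$ pairs. So the expected effect of moving $z$ is $O(W\lambda)$. Summing over the calls containing $y$ and $z$ gives $O(\lambda^2)$.

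(c) A disagreement with $t(z,w)$ requires a splitter ranked above $z$. This proves the second claim.

For the first claim, *mark* each call that contains $z$ or $w$ and has a splitter as its pivot. A call of weight $W$ is marked with probability at most $d/W$. So the marked calls have expected total weight $O(d\lambda)$. It suffices to show that every non-splitter $y$ between $z$ and $w$ lies in a marked call.

By symmetry, suppose the output order is $z,y,w$, and that $y\to z$ and $y\to w$. Consider the last call containing all three. Its pivot must be a splitter or $w$, since any other pivot contradicts the output order. If the pivot is $w$, then a later pivot $u$ in a call containing $z$ and $y$ has $z\to u\to y$. Also $u\to w$, so $u$ is a splitter. ∎

### 4.2 The relaxation

Sample $T$ by Proposition 8. Let $K^*$ be the minimum, over all rotation systems, of the number of crossings in Fact A. By Fact B,
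$$\mathbb EK^*\le\beta\operatorname{cr}(G).\tag3$$

Cut each non-tree edge into two pendant edges. It now defines a leaf-to-leaf path in the enlarged tree, which we call a *chord*. Write $\pi_v(x,y,z)=1$ if the edges $x,y,z$ occur clockwise at $v$, and $-1$ otherwise.

Disjoint chords do not cross. Intersecting chords $f,g$ are of two types.

**Type I.** They meet only at $v$, where they use edges $x,y$ and $z,w$ respectively. They do not cross exactly when
$$\pi_v(x,y,z)=\pi_v(x,y,w),\qquad\pi_v(z,w,x)=\pi_v(z,w,y).\tag{I}$$

**Type II.** They share a path with distinct end vertices $p,p'$ and end edges $x,x'$. Let $f_p,g_p$ be their other edges at $p$, and similarly at $p'$. They do not cross exactly when
$$\pi_p(x,f_p,g_p)=-\pi_{p'}(x',f_{p'},g_{p'}).\tag{II}$$

Relax each $\pi_v$ to an arbitrary alternating $\pm1$-valued function on triples. This is a Min-UnCut instance. We obtain functions $t_v$ for which only $K=O(\sqrt\lambda)K^*$ pairs of chords violate an equation.

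Now order all chords uniformly at random. For each vertex $v$ and incident edge $x$, run QuickSort on the tournament $t_v(x,\cdot,\cdot)$. The tokens of an element $y$ are the chords through both $x$ and $y$. Put $q_{v,x}(y,z)=1$ if $y$ precedes $z$ in the output, and $-1$ otherwise.

We show that these orders nearly satisfy (II), and then combine the orders at each vertex into one rotation.

**Lemma 10.** The expected number of type II pairs with $q_{p,x}(f_p,g_p)\ne-q_{p',x'}(f_{p'},g_{p'})$ is $O(K\lambda^2)$.

*Proof.* Let $F_x$ be the set of chords through $x$. For a given pair, abbreviate the two signs in the statement to $q_p$ and $q_{p'}$. Define $r_p$ and $r_{p'}$ in the same way, but using only the chords in $F_x\cap F_{x'}$ as tokens. It suffices to bound the failures of
$$q_p=-r_{p'},\qquad r_p=-r_{p'},\qquad q_{p'}=-r_p.$$

Fix $(p,x)$ and define two tournaments on $F_x$. For $f,g\in F_x$, let $(p',x')$ be the end of their common path on the side of $x$ away from $p$. Put
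$$B(f,g)=-t_{p'}(x',f_{p'},g_{p'}),\qquad
A(f,g)=\begin{cases}t_p(x,f_p,g_p)&f_p\ne g_p,\\B(f,g)&f_p=g_p.\end{cases}$$

In $A$, the classes with equal $f_p$ are modules. In $B$, each set $F_x\cap F_{x'}$ is a module, and within it the classes with equal $f_{p'}$ are modules. By Lemma 9(a), a pair with ends $(p,x)$ and $(p',x')$ receives sign $q_p$ from $\mathrm{QS}(A)$ and sign $-r_{p'}$ from $\mathrm{QS}(B)$.

The tournaments $A$ and $B$ differ only on violated pairs with an end at $(p,x)$. Summing Lemma 9(b) over $(p,x)$ bounds the failures of the first and third identities.

For the second identity, fix both ends and work on $F_x\cap F_{x'}$. Put $A'(f,g)=t_p(x,f_p,g_p)$ when $f_p\ne g_p$, and $B'(f,g)=-t_{p'}(x',f_{p'},g_{p'})$ when $f_{p'}\ne g_{p'}$. Fill in the undefined entries so that the two tournaments agree on them.

They then differ only on violated pairs with exactly these two ends. On any pair with these ends, their outputs give $r_p$ and $-r_{p'}$. Apply Lemma 9(b) and sum. ∎

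### 4.3 Rounding at one vertex

The *link* $L_v$ has the edges at $v$ as its vertices. It has an edge $xy$ for each chord that passes through $v$ along $x$ and $y$. Drawing each link on a circle, in the rotation attaining $K^*$, shows that
$$\sum_v\operatorname{cr}(L_v)\le K^*.\tag4$$

Let $K_v$ be the number of violated type I pairs at $v$. Given a cyclic order $\pi_v$, call a pair of link edges *bad* in either of these cases:

- they are disjoint and their ends alternate;
- they are $xy,xz$ with $y\ne z$, and $\pi_v(x,y,z)\ne q_{v,x}(y,z)$.

**Lemma 11.** One can sample $\pi_v$ so that the expected number of bad pairs is $O(\beta)(\lambda K_v+\operatorname{cr}(L_v))$. The expectation includes the random order of the chords.

*Proof.* Drop the subscript $v$. Define an antisymmetric form $I$ on the directed link edges by $I(\vec{xy},\vec{xz})=q_x(y,z)$ for $y\ne z$. Put $I=0$ on disjoint, parallel or equal edges. Reversing an edge changes the sign.

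*Step 1: on cycles, $I$ agrees with a sparse matrix.* For $b=\vec{xy}$, define a function on the link vertices by $s_b(x)=s_b(y)=0$ and otherwise
$$s_b(z)=q_x(y,z)-q_y(x,z)-t(x,y,z).$$
Reversing $b$ negates $s_b$. Put $Y(b,a)=I(b,a)-s_b(\partial a)$. Then
$$I(b,c)=Y(b,c)\quad\text{for every cycle }c.\tag5$$
We claim that $Y$ has an expected $O(\lambda K_v)$ nonzero entries.

For a link edge $a$ and a link vertex $y\notin a$, let $d_y(a)$ count the tokens of the splitters of the ends of $a$ in the tournament $t(y,\cdot,\cdot)$. Each such token forms a violated type I pair with $a$. Therefore $\sum_{a,y}d_y(a)\le4K_v$. There are three kinds of entries.

- For equal or parallel edges, $Y(b,a)=0$.
- For $b=\vec{xy}$ and $a=\vec{xz}$, we have $Y(b,a)=q_y(x,z)-t(y,x,z)$. If $xy$ has multiplicity $h$, this is nonzero with probability at most $d_y(a)/h$, by Lemma 9(c). These entries contribute $O(K_v)$.
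- For disjoint $b=\vec{xy}$ and $a$, a nonzero entry requires one of three events: the pair is violated, or $y$ lies between the ends of $a$ in $q_x$, or $x$ lies between them in $q_y$. By Lemma 9(c), these entries contribute $O(\lambda K_v)$.

*Step 2: the cyclic order.* We treat the components of the link separately and concatenate their orders, which creates no bad pairs. So assume that the link is connected.

Add one auxiliary loop $f'$ for each link edge $f$. This does not change the crossing number. Sample a spanning tree $R$ by Proposition 8, independently of the chord order.

Place the link vertices on a circle so that the edges of $R$ do not cross, and so that, clockwise from each $x$, its tree neighbours occur in the order $q_x$. To do this, insert leaves one at a time. Every region cut out by a noncrossing tree is convex and contains an arc of the circle, so a leaf can be inserted in any prescribed corner. Let $\pi$ be the resulting order.

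*Step 3: counting bad pairs.* Cut $\pi$ into a linear order. Let $J$ be the antisymmetric form on link vertices with $J(y,z)=1$ when $y$ precedes $z$. For distinct vertices,
$$J(y-x,z-x)=\pi(x,y,z),\qquad J(y-x,w-z)=\pi(x,y,w)-\pi(x,y,z).$$
So a pair $f,g$ is bad exactly when $J(\partial f,\partial g)\ne I(f,g)$.

No pair of edges of $R$ is bad. By bilinearity, $J(\partial f,\partial g)=I(f-C_f,g-C_g)$. Using (5) and the antisymmetry of $I$, we get
$$I(f,g)-J(\partial f,\partial g)=Y(f,C_g)-Y(g,C_f)-\tfrac12\big(Y(C_f,C_g)-Y(C_g,C_f)\big).$$

Define an antisymmetric matrix $Y^+$ by $Y^+(a,b)=Y(a,b)-Y(b,a)$ on link edges, $Y^+(f',a)=Y(f,a)$, and zero on pairs of loops. For a bad pair, at least one of
$$Y^+(C_{f'},C_g),\qquad Y^+(C_{g'},C_f),\qquad Y^+(C_f,C_g)$$
is nonzero. Since $\mathbb E|Y^+|=O(\lambda K_v)$, Proposition 8(b) finishes the proof. ∎

**Proof of Theorem 1.** Draw $G$ by Fact A, using the rotations from Lemma 11. Every crossing pair is bad at some vertex or is counted in Lemma 10. By (4), the expected number of crossings given $T$ is
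$$O(K\lambda^2)+O(\beta)(\lambda K+K^*)=O(\beta\lambda^3)K^*.$$
By (3), the overall expectation is $O(\beta^2\lambda^3)\operatorname{cr}(G)$. Finally, $m\le n^2$. ∎

## 5. A polylogarithmic loss for prescribed rotations

In Proposition 8, the losses of successive rounds multiply. We now build a hierarchy in which they add. Subdivide any loops, assigning the loop's row of the certificate to one of its halves.

### 5.1 The decomposition

Let $\delta(S)$ be the set of edges of $G$ leaving $S$. Fix $\gamma=c\rho^5$ for a sufficiently large constant $c$. Call $S$ *linked* if:

- $G[S]$ is connected;
- the inner ends of $\delta(S)$ are $\rho$-routable in $G[S]$;
- the outer ends of $\delta(S)$ are $\gamma$-routable in $G-S$.

In particular, $V(G)$ is linked.

Let $S$ be linked, with $|S|\ge2$. A partition of $S$ is *admissible* if each part is a singleton or a linked set of size at most $|S|/2$. Let $H$ be $G[S]$ with the parts contracted and the edges inside parts deleted. The *ports* of a part $C$ are the inner ends of $\delta(C)$.

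For $Y\subseteq V(H)$, let $\overline Y$ be its complement. Let $\operatorname{vol}(Y)$ count its ports, $d(Y)$ the edges of $H$ leaving it, and $b(Y)$ its ports belonging to $\delta(S)$. By (1),
$$\min(b(Y),b(\overline Y))\le\rho\,d(Y).\tag6$$

**Proposition 12.** One can efficiently find an admissible partition, a partition $W_1,\dots,W_r$ of $V(H)$, and nonempty connected sets $Z_i\subseteq W_i$ with the following properties. Write $U_i=W_1\cup\dots\cup W_i$.

- **(P1)** The ports of $Z_i$ are $O(\rho^3)$-routable in $H[Z_i]$.
- **(P2)** All ports can be sent to $\bigcup_iZ_i$ in $H$ with congestion $O(\rho)$.
- **(P3)** $e(Z_i,Z_{i+1})\ge d(U_i)/2$ for $1\le i<r$.

*Proof.* Start with the partition into singletons. We either find the required structure or decrease the total number of ports. The latter can happen at most $2m$ times.

**The improvement step.** Identify a set $Z\subseteq V(H)$ with the union of its parts. Call it *small* if it contains at most half the vertices of $S$ and $b(Z)\le b(\overline Z)$. Among disjoint sets, at most two are not small.

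We claim that the partition can be improved if a nonempty small set $Z$ satisfies:

$(*)$ $\operatorname{vol}(Z)\ge3\rho\,d(Z)$, and the outer ends of the $d(Z)$ edges leaving $Z$ in $H$ are $O(\rho^3)$-routable in $H-Z$.

By (R2), these ends are $O(\rho^4)$-routable in $G[S\setminus Z]$. We must also route the outer ends of the edges $x\in\delta(Z)\cap\delta(S)$. Match these edges to distinct edges $y\in\delta(S)\setminus\delta(Z)$.

Walk from $x$ to $y$ through the outer router of $S$, and enter $S$ along $y$. Then follow the inner router towards the inner end of $x$, stopping just before first entering $Z$. Each walk of either router is used at most once. So the congestion in $G-S$ is at most $\gamma$, and each edge of $G[S]$ entering $Z$ receives at most $\rho$ units.

Rule (R1) completes the routing with congestion $O(\rho^5)$ inside $S$, where the constant does not depend on $\gamma$. Thus the outer ends of $\delta(Z)$ are $\gamma$-routable in $G-Z$, **with the same $\gamma$**.

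Apply Lemma 4 to $G[Z]$, with $D=1$ and the inner ends of $\delta(Z)$ as terminals. By properties 2 and 3, all new parts are linked. By (6), their total number of ports is at most
$$1.1|\delta(Z)|\le1.1(\rho+1)d(Z)<\operatorname{vol}(Z).$$
Replacing the parts in $Z$ by the new parts is therefore an improvement.

**Step 1: finding cores.** Put $\Gamma=6\rho$. We choose disjoint connected *cores* $K_i\subseteq V(H)$.

Suppose a set $Y$ disjoint from the current cores has $\operatorname{vol}(Y)>2\Gamma d(Y)$. Such a set can be found by a minimum cut, and initially $V(H)$ qualifies. Apply Lemma 4 to $H[Y]$, with its ports as terminals and $D=\Gamma$. The resulting pieces $K$ satisfy
$$\sum_Kd(K)\le d(Y)+\frac{\operatorname{vol}(Y)}{10\Gamma}<\frac{\operatorname{vol}(Y)}\Gamma.$$
So some piece has $\operatorname{vol}(K)\ge\Gamma d(K)$. Add it as a core. Its ports are $\rho\Gamma$-routable inside it.

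When no such $Y$ remains, the max-flow min-cut theorem sends all ports to the cores with congestion $2\Gamma$. This gives (P2) for any supersets $Z_i$ of the cores.

**Step 2: growing the cores.** Consider disjoint sets $Z_i\supseteq K_i$. Let $R$ be the set of remaining vertices, and let $Z_{-i}=\bigcup_{j\ne i}Z_j$. Charge 3 for each edge between two different sets $Z_i$, and 2 for each edge between a set $Z_i$ and $R$.

Repeatedly reduce the total charge by replacing one $Z_i$ with a set between $K_i$ and $Z_i\cup R$. The best replacement is a minimum cut, and there are $O(m)$ reductions. At the end,
$$e(Y,\overline{Z_i})\le2e(Y,Z_i\setminus Y)\qquad(Y\subseteq Z_i\setminus K_i),\tag7$$
$$2e(Y,Z_i)\le2e(Y,R\setminus Y)+e(Y,Z_{-i})\qquad(Y\subseteq R).\tag8$$

By (7), $Z_i$ is connected, and its outgoing half-edges can be sent to $K_i$ inside $Z_i$ with congestion 2. Also $d(Z_i)\le2d(K_i)$, so
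$$\operatorname{vol}(Z_i)\ge3\rho\,d(Z_i).\tag9$$

To route the ports of $Z_i$, follow the flow of Step 1 until it reaches $K_i$ or is about to leave $Z_i$. In the second case, continue with the flow just obtained. The congestion is $O(\Gamma)$, and each port of $K_i$ receives $O(\Gamma)$ units. Rule (R1) gives (P1).

**Step 3: ordering the cores.** Contract each $Z_i$ to a vertex $z_i$, obtaining a graph $B$. Take a Gomory–Hu tree and partition $W_1,\dots,W_r$ for these vertices. If $r=1$, we are done.

Each tree edge $ij$ gives a minimum cut. By Menger's theorem, its edges are joined to $z_i$ by edge-disjoint paths on one side, and to $z_j$ on the other. By (P1) and (R2), constant congestion in $B$ gives congestion $O(\rho^3)$ in $H$.

If $i$ is a leaf of the tree, then $d(W_i)\le d(Z_i)$, so $W_i$ satisfies $(*)$. We can improve unless no leaf set is small. We may therefore assume that the tree is a path, numbered $1,\dots,r$, and that $Z_2,\dots,Z_{r-1}$ are small. Put $c_i=d(U_i)$.

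For $1<i<r$, take a minimum cut between $U_{i-1}$ and $\overline{U_i}$ in $B-z_i$. Let $p_i$ be its size and $A_i$ its side containing $U_{i-1}$. Put $A_1=\emptyset$, $A_r=\overline{Z_r}$ and $p_1=p_r=0$.

Suppose $p_i\ge\min(c_{i-1},c_i)/12$ for some $1<i<r$. By (8) and max-flow min-cut, the edges leaving $Z_i$ extend to edge-disjoint paths that leave $W_i$ without returning to $Z_i$. Continue these paths to $z_{i-1}$ or $z_{i+1}$. These two vertices receive at most $c_{i-1}$ and $c_i$ units respectively.

In $B-z_i$, the $p_i$ edge-disjoint paths between $U_{i-1}$ and $\overline{U_i}$ extend to paths between $z_{i-1}$ and $z_{i+1}$. Along them, move the smaller amount across with congestion at most 12. Together with (9), this shows that $Z_i$ satisfies $(*)$, and we improve.

Otherwise, fix $1\le i<r$ and put $p=p_i+p_{i+1}\le c_i/6$. The set $Y=A_{i+1}\setminus(A_i\cup Z_i)$ lies in $R$. At most $p$ edges leave it for vertices outside $Z_i\cup Z_{i+1}$. So (8) gives
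$$2e(Y,Z_i)\le2p+e(Y,Z_{i+1}),\qquad2e(Y,Z_{i+1})\le2p+e(Y,Z_i).$$
Hence $e(Y,Z_i)\le2p$. Since $A_i\cup Z_i$ separates $z_i$ from $z_{i+1}$,
$$c_i\le e(Z_i,Z_{i+1})+e(Y,Z_i)+p\le e(Z_i,Z_{i+1})+c_i/2.$$
This is (P3). ∎

### 5.2 The drawing

**Proposition 13.** A ribbon graph can be drawn in randomized polynomial time, with its given rotations, so that the expected number of crossings is $O(\lambda^{44})|X|$ for every certificate $X$.

*Proof.* Apply Proposition 12 recursively, starting from $V(G)$. This gives a hierarchy of depth $O(\lambda)$.

For every non-singleton set $S\ne V(G)$ in the hierarchy, independently sample a tree $T_S$ in $G[S]$ by Lemma 6. Its terminals are the inner ends of $\delta(S)$. Contracting $T_S$ determines a cyclic order $\sigma_S$ on $\delta(S)$.

Form $G_S$ from $G[S]$ and $\delta(S)$ by attaching all outer ends to a new vertex $s$, with rotation the reverse of $\sigma_S$. Put $G_{V(G)}=G$. Form $H_S$ from $G_S$ by contracting the tree $T_C$ of each non-singleton child $C$ and deleting the other edges inside $C$.

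The two vertices representing a cut $\delta(C)$ have opposite rotations. So drawings of all the $H_S$ on spheres can be glued along small discs around these vertices. The result is a drawing of $G$ with the given rotations and no additional crossings. It remains to draw each $H_S$.

Let $x_S$ count the nonzero pairs of $X$ with at least one edge in $G[S]$. Then $\sum_Sx_S=O(\lambda)|X|$.

**A certificate for $G_S$.** For $S=V(G)$, use $X$ itself. Otherwise, direct $\delta(S)$ outwards. For $e\in\delta(S)$, let $e^{\rm in}$ be the path in $T_S$ from its inner end to the root. Let $e^{\rm out}$ be $e$ followed by its walk in an independent sample of the outer router. For edges of $G[S]$, put $e^{\rm in}=e^{\rm out}=e$. Both maps send cycles of $G_S$ to cycles of $G$. Define
$$X_S(e,f)=X(e^{\rm in},f^{\rm out})+X(e^{\rm out},f^{\rm in})-X(e^{\rm in},f^{\rm in}).$$
This matrix is antisymmetric.

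Let $\omega_S$ be the intersection form of $G_S$. For any cycle $c$, the cycle $c-c^{\rm in}$ lies in $T_S\cup\delta(S)$. This ribbon subgraph is planar, by the choice of rotation at $s$. Therefore, for cycles $c,d$,
$$\omega_S(c,d)=\omega_S(c^{\rm in},d)+\omega_S(c,d^{\rm in})-\omega_S(c^{\rm in},d^{\rm in}).$$
Moreover, $\omega_S(c^{\rm in},d)=\omega(c^{\rm in},d^{\rm out})$, because $c^{\rm in}$ lies in $G[S]$, while $d$ and $d^{\rm out}$ agree on all edges meeting $S$. So $X_S$ is a certificate.

In expectation, an edge lies on $O(\rho\lambda)$ of the inner chains and at most $\gamma$ of the outer chains. These two families are independent, and the inner chains lie in $G[S]$. Lemma 6 bounds the last term of $X_S$. Thus
$$\mathbb E|X_S|=O(\rho\lambda\gamma+\rho^2\lambda^2)\,x_S=O(\lambda^{13})\,x_S.$$

**Contracting to one vertex.** We make four independent contractions. Lemma 7 is used with $D=1$.

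1. *Contract the children*, giving $H_S$. By Lemma 7, this multiplies the expected certificate size by $O(\lambda^6)$.

2. *Contract a tree in each $Z_i$.* By (P1) and Lemma 7, the factor is $O(\lambda^{14})$.

3. *Contract a uniformly random edge $a_i$ between $Z_i$ and $Z_{i+1}$, independently for each $i$.* These edges form a path.

   Give the vertices of $W_i$ position $i$. Give $s$, if present, a median position of the inner ends of $\delta(S)$. Let $\hat e$ be $e$ plus the segment of the path from the position of its head to the position of its tail. Fact C applies.

   By (6), the edge $a_i$ lies on at most $(\rho+1)d(U_i)$ of these segments. By (P3), each candidate for $a_i$ is chosen with probability at most $2/d(U_i)$. Different choices are independent, and $X(a_i,a_i)=0$ for any certificate. So the factor is $O(\rho^2)=O(\lambda^4)$.

4. *Contract a spanning tree of what remains.* All the $Z_i$ now form one vertex. By (P2), all half-edges can be sent to it with congestion $O(\rho)$; those at $s$ first cross their own edge. By Lemma 7, the factor is $O(\lambda^6)$.

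Fact A now draws $H_S$ with an expected $O(\lambda^{13+6+14+4+6})x_S=O(\lambda^{43})x_S$ crossings. Summing over $S$ proves the proposition. ∎

**Proof of Theorem 2.** The hierarchy and all the trees above are chosen without reference to the rotations. Sample them first. Give each vertex of $G$ a variable $\pm1$ specifying the orientation of its prescribed cyclic order.

In each $H_S$, expand the children into their trees $T_C$, and expand $s$ into a mirror copy of $T_S$. The chosen spanning tree of $H_S$ becomes a tree whose vertices are copies of vertices of $G$. By (I) and (II), whether two chords cross is either independent of the variables or determined by the product of two of them.

Minimizing the total number of crossings is therefore a Min-UnCut instance plus a nonnegative constant. By Fact B and Proposition 13, its expected value at the orientations of an optimal drawing is $O(\lambda^{44})$ times the optimum. The Min-UnCut algorithm loses a further factor $O(\sqrt\lambda)$.

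When $\Delta\le3$, all rotation systems agree up to reversal at each vertex. For general $\Delta$, apply the reduction of [CMT]. ∎

## 6. Proof of Theorem 3

By Fact B, it suffices to prove the following statement. Every ribbon graph with a certificate $X$ of size at most $k$ has a drawing with its given rotations and at most $c|X|\log^{44}(k+2)$ crossings, for an absolute constant $c$.

We use induction on the number of edges, treating components separately. If every row of $X$ is nonzero, there are at most $2k$ edges, and Proposition 13 applies. Otherwise, let $e$ have a zero row.

If $e$ is not a loop, contract it. The restriction of $X$ is still a certificate. Apply induction and undo the contraction.

If $e$ is a loop at $v$, its ends divide the other half-edges at $v$ into two intervals. Delete $e$ and split $v$ into $v_1,v_2$ accordingly. These vertices lie in different components, since a path between them would give a cycle $d$ with $\omega(e,d)=1$, contradicting the zero row.

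Each component is a ribbon subgraph of the original graph. The components inherit certificates whose sizes sum to at most $|X|$, so we may draw them by induction. Choose the outer face of the second drawing at the corner where $v_2$ was split off. Shrink this drawing and attach it at the corresponding corner of $v_1$. Finally, draw $e$ around it. This restores the rotation at $v$ and adds no crossings. ∎
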